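\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\AC}{AC}
\newcommand{\schur}[1]{\Vert #1\Vert_{\mathrm s}}

\numberwithin{equation}{section}

\begin{document}

\title[Topologically simple radical Banach algebras]{On topologically simple radical Banach algebras associated with a dynamical system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Banach algebras that are both radical and topologically simple, which solves an old existence problem in Banach algebra theory. The algebras are triangular relatives of the crossed product $\ell^1(\Sigma)$ of a topological dynamical system $\Sigma$. One of them has a contractive approximate identity. Others are topologically nilpotent, with products of $N$ elements decaying at any prescribed rate. All are separable and have an isometric involution. It is determined which ergodic measures of a metrizable system carry such an algebra, and a topologically simple Banach Lie algebra with only quasinilpotent adjoint operators is obtained. The construction rests on a partial order on the orbits of an odometer, which takes over the role of minimality, and on an algebra norm that obeys the dominated convergence theorem.
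\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

A homeomorphism $\sigma$ of a compact Hausdorff space $X$ gives rise to a Banach algebra $\ell^1(\Sigma)$ of crossed product type, where $\Sigma=(X,\sigma)$. De Jeu, Svensson and Tomiyama \cite{dJST} showed that much of its ideal structure can be read off from the dynamics. In particular, it is simple exactly when $X$ is infinite and $\Sigma$ is minimal. They also found behaviour that is impossible for a $C^*$-algebra, and they put these algebras forward as a concrete class on which general Banach algebra theory can be studied. For later work on these algebras and their analogues for other groups, see \cite{dJT}, \cite{GR}, and \cite{omland}.

The algebras $\ell^1(\Sigma)$ share one feature with $C^*$-algebras: they are semisimple. It is a basic question whether the absence of closed ideals forces this. A topologically simple Banach algebra is either primitive or radical, and it has long been asked whether the second alternative occurs; see \cite{cusack}, \cite{dixon_radicals}, \cite{TS}, and, for background, \cite{dales}. The question has a bearing on automatic continuity. Cusack \cite{cusack} showed that a discontinuous derivation on a semiprime Banach algebra, or a discontinuous epimorphism onto one, would produce a topologically simple radical Banach algebra. A proof that there are none would therefore have settled these problems.

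In ring theory the corresponding questions have been answered: there are simple radical rings \cite{SC}, and even simple nil rings \cite{smoktunowicz}. For Banach algebras, the closest result known to us is due to Read \cite{read} and Dixon \cite{dixon_radicals}. Read constructed a quasinilpotent operator without non-trivial closed invariant subspaces, and it follows that a radical Banach algebra can have a topologically irreducible representation. In the opposite direction, a radical Banach algebra with a non-zero compact element is not topologically simple \cite{TS}. To our knowledge, the existence problem itself has remained open.

In this paper we show that topologically simple radical Banach algebras exist, and that dynamical systems supply them. We obtain two kinds, both separable and with an isometric involution (Theorem~\ref{thm:main}). An algebra of the first kind is as close to being nilpotent as one wishes: given any positive numbers $r_2,r_3,\ldots$, it can be arranged that
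\[
\Vert a_1\cdots a_N\Vert\leq r_N\Vert a_1\Vert\cdots\Vert a_N\Vert\qquad(N\geq2).
\]
It is the completion, in a new norm, of a subalgebra of $\ell^1(\Sigma_0)$, where $\Sigma_0$ is an odometer. An algebra of the second kind has a contractive approximate identity. We also show that an ergodic measure of a metrizable system carries a topologically simple radical algebra exactly when it is not concentrated on a periodic orbit (Theorem~\ref{thm:systems}).

The difficulty is that the two required properties pull in opposite directions. In a radical Banach algebra the equation $a=bac$ forces $a=0$, and yet every non-zero element has to generate a dense ideal. We reconcile them in three steps. First, we order the orbits of an odometer in such a way that almost every interval contains an interval from any given set of positive measure. Secondly, the kernels that are triangular for this order form an increasing union of nilpotent algebras, and a diagonal rescaling makes each of these arbitrarily small inside the next one. This will make the completion radical. Thirdly, the supremum norms in the definition of $\ell^1(\Sigma)$ are replaced with a norm for which dominated convergence holds. Null sets can then be ignored, and the ideal generated by an element is governed by its support.

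Several ingredients have precedents. Algebras of kernels on a measured equivalence relation go back to Feldman and Moore \cite{FM}. Triangular algebras of such kernels, and the description of their bimodules by supports, were developed for von Neumann algebras by Muhly, Saito and Solel \cite{MSS}. The use of a dense order to make a triangular structure homogeneous is due to McLain \cite{mclain}. Schaefer \cite{schaefer} showed that a positive operator without non-trivial closed invariant lattice ideals can be quasinilpotent, and building a norm in rapidly separated stages is familiar from work on invariant subspaces such as \cite{read}. Our proofs do not depend on these results. The algebras below are not commutative, and we leave the commutative version of the problem open, as well as the automatic continuity problems mentioned above.

The paper is organised as follows.

Section~\ref{sec:preliminaries} introduces the odometer, the order on its orbits, and the kernels, and establishes the property of the order that replaces minimality.

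In Section~\ref{sec:algebra} the Banach algebra $A$ is defined. The main point is a dominated convergence theorem for its norm, from which a description of its closed bimodules follows.

Section~\ref{sec:ideal_structure} shows that $A$ is topologically simple and radical, and contains the main theorem and its consequences.

\section{Definitions and preliminaries}\label{sec:preliminaries}

We begin with terminology, and then describe the dynamical system and the kernels from which the algebras are built.

\subsection{Algebras}\label{subsec:algebras}
All algebras are complex, and ideals are two-sided. For an algebra $A$, we write $A^N$ for the linear span of the products of $N$ elements. A Banach algebra $A$ is \emph{topologically simple} if $A^2\neq\{0\}$ and its only closed ideals are $\{0\}$ and $A$. In that case $A^N$ is dense in $A$, for all $N$. It is \emph{radical} if $\Vert a^N\Vert^{1/N}\to0$, for all $a\in A$. We put
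\[
\pi_N(A)=\sup\{\Vert a_1\cdots a_N\Vert:\Vert a_1\Vert,\ldots,\Vert a_N\Vert\leq1\},
\]
and call $A$ \emph{topologically nilpotent} if $\pi_N(A)^{1/N}\to0$; cf.\ \cite{dixon_nilpotent}.

If $\Sigma=(X,\sigma)$ is a topological dynamical system, then $\ell^1(\Sigma)$ consists of the series $a=\sum_{k\in\mathbb Z}a_k\delta^k$ with $a_k\in C(X)$ and $\sum_k\Vert a_k\Vert_\infty<\infty$. The product is given by
\begin{equation}\label{eq:twisted}
(ab)_n(x)=\sum_{k\in\mathbb Z}a_k(x)\,b_{n-k}(\sigma^{-k}x).
\end{equation}
The finite sums form a subalgebra, denoted by $c_{00}(\Sigma)$.

\subsection{Dynamics}\label{subsec:dynamics}
We treat two cases simultaneously. In the \emph{discrete case}, $\Omega=\{0\}$, with mass one. In the \emph{continuous case}, $\Omega=[-\frac12,\frac12]$, with Lebesgue measure. Nothing is lost on a first reading by considering only the discrete case.

We define sets $W_n$, height functions $h_n:W_n\to\mathbb R$, and positive integers $H_n$ with $|h_n|\leq H_n$. Let $W_0=\Omega$, $h_0(s)=s$, and $H_0=1$. Given these data for $n$, put
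\[
q_n=4H_n,\qquad J_n=n+2,\qquad B_n=J_n\,q_n^{J_n+1},
\]
and
\[
K_{n+1}=\{1,\ldots,J_n\}\times\{-B_n,\ldots,B_n\},\qquad W_{n+1}=W_n\times K_{n+1}.
\]
For $w\in W_n$ and $k=(j,l)\in K_{n+1}$, we write $wk$ for the corresponding element of $W_{n+1}$, and we let
\begin{equation}\label{eq:height}
h_{n+1}(wk)=q_n^{\,j}\,h_n(w)+l,\qquad H_{n+1}=q_n^{J_n}H_n+B_n.
\end{equation}
Thus $W_{n+1}$ consists of many copies of $W_n$, placed on the real line at many scales and in many positions. The following lemma says that, for most of these copies, a given gap contains an entire copy of the next smaller scale.

\begin{lemma}\label{lem:gap}
Let $v,w\in W_n$ be such that $h_n(w)-h_n(v)\geq1$. Then there exist a subset $D$ of $K_{n+1}$ with $|D|\geq(1-2/J_n)|K_{n+1}|$, and an injection $k\mapsto k'$ of $D$ into $K_{n+1}$, such that
\[
h_{n+1}(vk)<h_{n+1}(v'k')<h_{n+1}(wk),
\]
for all $k\in D$ and all $v'\in W_n$.
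\end{lemma}

\begin{proof}
Write $q$, $J$, and $B$ for $q_n$, $J_n$, and $B_n$. For $1\leq j\leq J$, let $c_j$ be the integer part of $q^j(h_n(v)+\frac12)$. Then $|c_j|\leq q^{J+1}=B/J$. For $k=(j,l)$, put $k'=(j-1,l+c_j)$, and let $D$ be the set of those $k\in K_{n+1}$ for which $k'\in K_{n+1}$. The map $k\mapsto k'$ is injective. The complement of $D$ consists of the pairs with $j=1$ and, for each other $j$, of at most $B/J$ pairs. This gives the estimate for $|D|$.

If $k=(j,l)\in D$, then $j\geq2$, and
\[
h_{n+1}(v'k')-h_{n+1}(vk)=q^{j-1}h_n(v')+\bigl(c_j-q^jh_n(v)\bigr).
\]
The first term on the right has modulus at most $q^j/4$, and the second lies between $q^j/2-1$ and $q^j/2$. Their sum is therefore strictly between $0$ and $q^j$. Since $h_{n+1}(wk)-h_{n+1}(vk)\geq q^j$, the lemma follows.
\end{proof}

For $n\geq0$, let $X_n=\prod_{i>n}K_i$, and let $\mu_n$ be the product of the uniform probability measures. Put $Y=\Omega\times X_0$, with the product probability measure $\mu$. For each $n$ we have $Y=W_n\times X_n$, and we write the points of $Y$ accordingly as $vt$, with $v\in W_n$ and $t\in X_n$. The sets
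\[
R_n=\{(vt,wt):v,w\in W_n,\ t\in X_n\}
\]
form an increasing sequence of Borel equivalence relations on $Y$. Let $R$ be their union.

Enumerate each $K_n$, and let $\sigma_0:X_0\to X_0$ be addition of one with carry. The odometer $\Sigma_0=(X_0,\sigma_0)$ is minimal, and $\mu_0$ is an ergodic invariant measure for it. In the discrete case $Y=X_0$, and the classes of $R$ are the orbits of $\sigma_0$, except that one orbit is the union of two classes.

Define $d_n:R_n\to[-2H_n,2H_n]$ by $d_n(vt,wt)=h_n(w)-h_n(v)$. Then
\begin{equation}\label{eq:cocycle}
d_n(x,z)=d_n(x,y)+d_n(y,z),
\end{equation}
whenever $x$, $y$, and $z$ lie in one class of $R_n$. By \eqref{eq:height}, at each point of $R_n$ the function $d_{n+1}$ equals $d_n$ multiplied by a factor which is at least $4$. Hence the sets
\[
P_n=\{(x,y)\in R_n:d_n(x,y)\geq1\}\qquad(n\geq1)
\]
increase with $n$, and their union $P$ satisfies
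\[
P\cap R_n=\{(x,y)\in R_n:d_n(x,y)>0\}.
\]
In particular, $P$ is a strict partial order on $Y$.

Finally, let $\iota:Y\to Y$ change the sign of the coordinate in $\Omega$, and replace each coordinate $(j,l)$ with $(j,-l)$. By induction, $\iota$ changes the sign of every height, so that
\begin{equation}\label{eq:flip}
d_n(\iota y,\iota x)=d_n(x,y).
\end{equation}

\subsection{Kernels}\label{subsec:kernels}
Each $W_n$, and each class of $R$, is the product of $\Omega$ and a countable set. We give it the product of the measure on $\Omega$ and counting measure, and we denote integration with respect to this measure by $dv$, $dy$, and so on. Define a measure $\nu$ on $R$ by
\[
\int_Ra\,d\nu=\int_Y\Bigl(\int a(x,y)\,dy\Bigr)\,d\mu(x).
\]
If $\kappa_n=|K_1|\cdots|K_n|$, then
\begin{equation}\label{eq:measure}
\int_{R_n}a\,d\nu=\frac1{\kappa_n}\int_{X_n}\int_{W_n}\int_{W_n}a(vt,wt)\,dv\,dw\,d\mu_n(t).
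\end{equation}
Hence $\nu$ is invariant under $(x,y)\mapsto(y,x)$, and $0<\nu(P_n)<\infty$, for all $n\geq1$.

A \emph{kernel} is a Borel function on $R$, where functions that agree almost everywhere are identified. The product of two kernels is
\[
(ab)(x,z)=\int a(x,y)\,b(y,z)\,dy,
\]
provided that the integral converges absolutely almost everywhere. For non-negative kernels we allow the value $\infty$. Fubini's theorem, applied on the spaces $W_n\times\cdots\times W_n\times X_n$, shows that the product does not depend on the representatives, and that it is associative whenever the iterated integrals converge absolutely. The pointwise product of two kernels is written as $\phi\cdot a$. If $f$ is a bounded Borel function on $Y$, we put
\[
(fa)(x,y)=f(x)a(x,y),\qquad(af)(x,y)=a(x,y)f(y),
\]
so that $(af)b=a(fb)$.

We will use the norm $\Vert a\Vert_1$ of $L^1(R,\nu)$, and the Schur norm
\[
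\schur a=\max\Bigl(\esssup_x\int|a(x,y)|\,dy,\ \esssup_y\int|a(x,y)|\,dx\Bigr).
\]
By Fubini's theorem and the symmetry of $\nu$,
\begin{equation}\label{eq:schur}
\schur{ab}\leq\schur a\schur b,\qquad
\max(\Vert ab\Vert_1,\Vert ba\Vert_1)\leq\schur a\Vert b\Vert_1,\qquad
\Vert a\Vert_1\leq\schur a.
\end{equation}

For $n\geq1$, let $T_n$ be the space of kernels of finite Schur norm that are supported in $P_n$, i.e., that vanish almost everywhere outside $P_n$. By \eqref{eq:cocycle}, the $T_n$ form an increasing sequence of nilpotent algebras. Their union is denoted by $T$.

\subsection{A preparatory result on the order}\label{subsec:order}
The next proposition is the dynamical input for topological simplicity. In the discrete case it states that, if $E\subset P$ has positive measure, then for almost every $(x,z)\in P$ there is a pair $(y,y')\in E$ that lies strictly between $x$ and $z$.

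\begin{proposition}\label{prop:order}
Let $a$ and $p$ be non-negative kernels. Suppose that $a\neq0$, and that $p>0$ almost everywhere on $P$. Then $pap>0$ almost everywhere on $P$.
\end{proposition}

\begin{proof}
We choose non-negative representatives with $p>0$ everywhere on $P$, and we let $Z$ be the set of points of $P$ where $pap$ vanishes. Put
\[
E_n=\Bigl\{t\in X_n:\int_{W_n}\int_{W_n}a(vt,wt)\,dv\,dw>0\Bigr\}.
\]
If $k\in K_{n+1}$ and $t\in X_{n+1}$ are such that $kt\in E_n$, then $t\in E_{n+1}$. The subsets $K_1\times\cdots\times K_n\times E_n$ of $X_0$ therefore increase with $n$, and their union is a tail event. It has positive measure, since $a\neq0$. By Kolmogorov's zero-one law, $\mu_n(E_n)\to1$. Hence
\[
\theta_n:=2/J_n+1-\mu_n(E_n)\longrightarrow0.
\]

Fix $v,w\in W_n$ with $h_n(w)-h_n(v)\geq1$. We claim that
\begin{equation}\label{eq:claim}
\mu_n\bigl(\{t\in X_n:(vt,wt)\in Z\}\bigr)\leq\theta_n.
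\end{equation}
Take $D$ and $k\mapsto k'$ as in Lemma~\ref{lem:gap}. For $t\in D\times X_{n+1}$, let $t'\in X_n$ be obtained by replacing the first coordinate $k$ of $t$ with $k'$. The map $t\mapsto t'$ is a measure preserving injection, and its domain has measure at least $1-2/J_n$. Thus, for all $t$ outside a set of measure at most $\theta_n$, the point $t'$ is defined and lies in $E_n$. For such $t$, the lemma shows that $(vt,v't')\in P$ and $(w't',wt)\in P$, for all $v',w'\in W_n$. Consequently,
\[
(pap)(vt,wt)\geq\int_{W_n}\int_{W_n}p(vt,v't')\,a(v't',w't')\,p(w't',wt)\,dv'\,dw'>0.
\]
This proves \eqref{eq:claim}.

Now fix $m\geq1$. For each $n\geq m$, the set $P_m$ has the form $\{(vt,wt):(v,w)\in Q,\ t\in X_n\}$, where $Q$ is a Borel subset of $W_n\times W_n$ on which $h_n(w)-h_n(v)\geq1$. By \eqref{eq:measure} and \eqref{eq:claim}, $\nu(Z\cap P_m)\leq\theta_n\nu(P_m)$. Letting $n\to\infty$, we find that $Z\cap P_m$ is a null set. Since $m$ was arbitrary, so is $Z$.
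\end{proof}

\section{The Banach algebra $A$}\label{sec:algebra}

In this section we complete $T$ to a Banach algebra $A$. The completion takes place inside $L^1(R,\nu)$, so that the elements of $A$ are still kernels. The principal result is Theorem~\ref{thm:bimodules}, which describes the closed subspaces of $A$ that are stable under multiplication by functions on $Y$.

Fix a sequence $(\epsilon_m)_{m\geq1}$ in $(0,1]$. Put $M_0=1$, and define, for $m\geq1$,
\[
\Lambda_m=\frac{mM_{m-1}}{\epsilon_m},\qquad M_m=\Lambda_m^{2H_m}.
\]
Then $\Lambda_m\geq1$ and $M_m\geq M_{m-1}$. For a kernel $a$ supported in $R_m$, let
\[
\gamma_m(a)=\Lambda_m^{-d_m}\cdot a.
\]
This is conjugation by a diagonal operator: by \eqref{eq:cocycle}, $\gamma_m(ab)=\gamma_m(a)\gamma_m(b)$. If $a$ is supported in $P\cap R_m$, then $|\gamma_m(a)|\leq|a|$, and for $a\in T_m$ we have
\begin{equation}\label{eq:rescaling}
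M_m^{-1}|a|\leq|\gamma_m(a)|\leq\Lambda_m^{-1}|a|.
\end{equation}

The unit ball of $A$ will be generated by the union $U$ of the sets
\begin{align*}
U_0&=\{a\in T:a\text{ is supported in }R_0\text{ and }\schur a\leq1\},\\
U_m&=\{a\in T_m:\schur{\gamma_m(a)}\leq\epsilon_m\text{ and }\Vert\gamma_m(a)\Vert_1\leq M_m^{-1}\}\qquad(m\geq1).
\end{align*}
The set $U_0$ serves only to provide an approximate identity in the continuous case. In the discrete case $R_0$ is the diagonal, and $U_0=\{0\}$. By \eqref{eq:schur} and \eqref{eq:rescaling},
\begin{equation}\label{eq:bounds}
\Vert u\Vert_1\leq1\quad\text{and}\quad\schur u\leq M_m\qquad(u\in U_m,\ m\geq0).
\end{equation}

\begin{lemma}\label{lem:products}
Let $m\geq1$, and let $a_1,\ldots,a_N$ be kernels of finite Schur norm that are supported in $P\cap R_m$.
\begin{enumerate}
\item If more than $2H_m$ of the $a_i$ are in $T_m$, then $a_1\cdots a_N=0$.
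\item If $a_{i_0}\in U_m$, then $a_1\cdots a_N\in\bigl(\prod_{i\neq i_0}\schur{\gamma_m(a_i)}\bigr)U_m$.
\item If $u\in U_n$ and $0\leq n\leq m$, then $u$ is supported in $P\cap R_m$, and $\schur{\gamma_m(u)}\leq1$. If $n\geq1$, then even $\schur{\gamma_m(u)}\leq\epsilon_m$.
\end{enumerate}
Moreover, $U$ is closed under multiplication.
\end{lemma}

\begin{proof}
If $j$ of the factors are in $T_m$, then \eqref{eq:cocycle} shows that the product is supported in the subset of $R_m$ where $d_m\geq j$. Since $d_m\leq2H_m$, this proves (1). It also shows that the product in (2) lies in $T_m$. The two estimates needed for (2) follow from \eqref{eq:schur}, because $\gamma_m$ is multiplicative.

In (3), the statement on the support is clear. The estimate holds by definition for $n=m$, and it follows from $|\gamma_m(u)|\leq|u|$ for $n=0$. If $1\leq n<m$, then $u\in T_m$, and \eqref{eq:rescaling} and \eqref{eq:bounds} give $\schur{\gamma_m(u)}\leq M_n/\Lambda_m\leq\epsilon_m$.

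By (2) and (3), a product of an element of $U_m$ and an element of $U_n$, in either order, is in $U_m$ if $n\leq m$ and $m\geq1$. The product of two elements of $U_0$ is in $U_0$, by \eqref{eq:schur}.
\end{proof}

We now define $A$ as the space of all kernels of the form
\begin{equation}\label{eq:expansion}
a=\sum_{i=1}^\infty\alpha_iu_i,\qquad\text{where }u_i\in U,\ \alpha_i\in\mathbb C,\text{ and }\sum_{i=1}^\infty|\alpha_i|<\infty.
\end{equation}
The series converges in $L^1(R,\nu)$, by \eqref{eq:bounds}. We let $\Vert a\Vert$ be the infimum of $\sum_i|\alpha_i|$ over all such expansions of $a$. Every element of $A$ is supported in $P$.

\begin{proposition}\label{prop:banach}
The space $A$ is a Banach algebra for the product of kernels, and $a^*(x,y)=\overline{a(\iota y,\iota x)}$ defines an isometric involution on it. If $a\in A$ and $\phi$ is a bounded kernel, then $\phi\cdot a\in A$ and $\Vert\phi\cdot a\Vert\leq\Vert\phi\Vert_\infty\Vert a\Vert$.
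\end{proposition}

\begin{proof}
By \eqref{eq:bounds}, summation defines a contraction $\ell^1(U)\to L^1(R,\nu)$, and $A$ is its range with the quotient norm. Hence $A$ is a Banach space, and $\Vert a\Vert_1\leq\Vert a\Vert$. If $|\phi|\leq1$, then pointwise multiplication by $\phi$ maps each $U_m$ into itself. This gives the last statement, and it shows that $|u|\in U$ if $u\in U$.

Let $a=\sum_i\alpha_iu_i$ and $b=\sum_j\beta_ju_j'$ be expansions as in \eqref{eq:expansion}. The products $|u_i|\,|u_j'|$ are in $U$, by Lemma~\ref{lem:products}, so they have $L^1$-norm at most one. By Tonelli's theorem, the product of the kernels $\sum_i|\alpha_iu_i|$ and $\sum_j|\beta_ju_j'|$ is integrable. Hence $ab$ is defined almost everywhere, and
\[
ab=\sum_{i,j}\alpha_i\beta_j\,u_iu_j'.
\]
It follows that $ab\in A$, that $\Vert ab\Vert\leq\Vert a\Vert\,\Vert b\Vert$, and that the product is associative.

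The map $\iota$ preserves the measures and the relations $R_n$. Therefore $a\mapsto a^*$ reverses products, and it preserves the $L^1$-norm and the Schur norm. By \eqref{eq:flip} it preserves each $T_m$ and commutes with $\gamma_m$. Thus it maps $U$ onto itself.
\end{proof}

The next result contains the decisive property of the norm. An element of $T_n$ belongs to every later $T_m$, and we are free to estimate its norm at whichever stage is most favourable.

\begin{proposition}\label{prop:dominated}
The algebra $T$ is a dense subalgebra of $A$, and the following hold.
\begin{enumerate}
\item Let $n$ be fixed. If $(a_i)$ is a sequence in $T_n$ such that $\sup_i\schur{a_i}<\infty$ and $\Vert a_i\Vert_1\to0$, then $\Vert a_i\Vert\to0$.
\item If $(\phi_i)$ is a uniformly bounded sequence of kernels that tends to zero almost everywhere, then $\Vert\phi_i\cdot a\Vert\to0$, for all $a\in A$.
\item The algebra $A$ is separable.
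\end{enumerate}
\end{proposition}

\begin{proof}
For $a\in T_m$, \eqref{eq:rescaling} gives $\Vert\gamma_m(a)\Vert_1\leq\Vert a\Vert_1$ and
\begin{equation}\label{eq:small}
\schur{\gamma_m(a)}\leq\frac{\epsilon_m}{m}\schur a.
\end{equation}
Hence $a$ is a multiple of an element of $U_m$, and
\begin{equation}\label{eq:key}
\Vert a\Vert\leq\max\Bigl(\frac{\schur a}{m},\ M_m\Vert a\Vert_1\Bigr)\qquad(a\in T_m).
\end{equation}
In particular, $T\subset A$. It is dense because it contains $U$.

In the situation of (1), inequality \eqref{eq:key} shows that $\limsup_i\Vert a_i\Vert\leq m^{-1}\sup_i\schur{a_i}$, for every $m\geq n$. This proves (1).

For (2), the last statement of Proposition~\ref{prop:banach} and the density of $T$ allow us to assume that $a\in T_n$, for some $n$. The kernels $\phi_i\cdot a$ are then in $T_n$, their Schur norms are bounded, and they tend to zero in $L^1(R,\nu)$. Hence (1) applies.

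As to (3), let $T_{n,r}=\{a\in T_n:|a|\leq r\}$, for $n,r\geq1$. By (2), the union of these sets is dense in $A$. The Schur norm is at most $r\kappa_n$ on $T_{n,r}$. By (1), the topology of $A$ therefore coincides on $T_{n,r}$ with that of the separable space $L^1(R,\nu)$.
\end{proof}

Let us call a linear subspace $V$ of $A$ a \emph{bimodule} if $fag\in V$, for all $a\in V$ and all bounded Borel functions $f$ and $g$ on $Y$. By Proposition~\ref{prop:banach}, $A$ itself is a bimodule.

\begin{theorem}\label{thm:bimodules}
Let $V$ be a closed bimodule in $A$, and let $a\in V$. If $b\in A$ vanishes almost everywhere on the set where $a$ vanishes, then $b\in V$. In particular, $|a|\in V$, and $V=A$ if $a\neq0$ almost everywhere on $P$.
\end{theorem}

\begin{proof}
Consider the bounded Borel functions $\phi$ on $R$ such that $\phi\cdot V\subset V$. They form a vector space, which contains the indicator function of $R\cap(F\times F')$, for all Borel subsets $F$ and $F'$ of $Y$. By Proposition~\ref{prop:dominated}(2), this space is closed under bounded pointwise limits of sequences. The monotone class theorem shows that it contains all bounded Borel functions on $R$.

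Let $\phi_i$ be equal to $b/a$ where $0<|b|\leq i|a|$, and to zero elsewhere. Then $\phi_i\cdot a\in V$, and $b-\phi_i\cdot a=\chi_i\cdot b$, where $\chi_i$ is the indicator function of the set where $|b|>i|a|$. Since $\chi_i\to0$ almost everywhere, a second application of Proposition~\ref{prop:dominated}(2) shows that $\phi_i\cdot a\to b$.
\end{proof}

\begin{remark}
In \cite[Proposition~2.4]{dJST}, the coefficients of an element of $\ell^1(\Sigma)$ are separated from each other by multiplying on both sides with functions on the underlying space. Theorem~\ref{thm:bimodules} plays that role here. Its counterpart for weak$^*$-closed bimodules in a von Neumann algebra is the spectral theorem for bimodules in \cite{MSS}.
\end{remark}

\section{The ideal structure of $A$}\label{sec:ideal_structure}

We now combine the results of the previous sections. We will:
\begin{itemize}
\item show that $A$ is topologically simple (Theorem~\ref{thm:simple}) and radical (Theorem~\ref{thm:radical});
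\item obtain the two kinds of examples (Theorem~\ref{thm:main});
\item determine which ergodic measures carry such an algebra (Theorem~\ref{thm:systems});
\item show that $A$ is also topologically simple as a Lie algebra (Theorem~\ref{thm:lie}).
\end{itemize}
Unless stated otherwise, both cases for $\Omega$ are allowed, and the sequence $(\epsilon_m)$ is arbitrary.

\begin{theorem}\label{thm:simple}
The Banach algebra $A$ is topologically simple.
\end{theorem}

\begin{proof}
The indicator function of $P_n$ is a non-zero element of $T_n$. A sum of these functions with sufficiently small positive coefficients is a non-negative element $p$ of $A$ that is strictly positive on $P$.

The closure of $A^3$ is a bimodule, since $f(abc)g=(fa)b(cg)$. It contains $ppp$, which is strictly positive almost everywhere on $P$, by Proposition~\ref{prop:order}. Hence $A^3$ is dense in $A$, by Theorem~\ref{thm:bimodules}. In particular, $A^2\neq\{0\}$.

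Let $I$ be a non-zero closed ideal, and put
\[
V=\{a\in A:bac\in I\text{ for all }b,c\in A\}.
\]
This is a closed subspace that contains $I$. It is a bimodule, since $b(fag)c=(bf)a(gc)$. Choose a non-zero $a\in I$. Theorem~\ref{thm:bimodules} shows that $|a|\in V$, so that $p|a|p\in I\subset V$. By Proposition~\ref{prop:order}, $p|a|p$ is strictly positive almost everywhere on $P$. Applying Theorem~\ref{thm:bimodules} once more, we find that $V=A$. This means that $A^3\subset I$, and hence $I=A$.
\end{proof}

This should be compared with \cite[Theorem~4.2]{dJST}, where minimality is used to show that a non-zero closed ideal of $\ell^1(\Sigma)$ contains the identity. Here Proposition~\ref{prop:order} provides a strictly positive element instead.

\begin{theorem}\label{thm:radical}
The Banach algebra $A$ is radical.
\end{theorem}

\begin{proof}
Let $a\in A$ and $\eta>0$. Write $a=b+c$, where $b\in T$ and $c=\sum_i\alpha_iu_i$, with $u_i\in U$ and $\sum_i|\alpha_i|\leq\eta$. Choose $m_0\geq1$ such that $b\in T_{m_0}$ and $\schur b\leq\eta m_0$. By \eqref{eq:small}, $\schur{\gamma_m(b)}\leq\eta$, for all $m\geq m_0$. Put
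\[
C=\max(1,\Vert b\Vert/\eta)^{2H_{m_0}}.
\]

We claim that $\Vert e\Vert\leq C\eta^j$, whenever $e$ is a product in which $j$ factors are equal to $b$ and all other factors are in $U$. Assign to each of these other factors an index $m$ such that it lies in $U_m$. Suppose first that one of the indices exceeds $m_0$, and let $m$ be the largest index. Then parts (2) and (3) of Lemma~\ref{lem:products} show that $\Vert e\Vert\leq\eta^j$. If no index exceeds $m_0$, then all factors are supported in $P\cap R_{m_0}$. In that case $e=0$ if $j>2H_{m_0}$, by part (1) of the lemma, and $\Vert e\Vert\leq\Vert b\Vert^j\leq C\eta^j$ otherwise. This proves the claim.

Now expand $(b+c)^N$ into $2^N$ words in $b$ and $c$. A word with $j$ letters $b$ is an absolutely convergent linear combination of products as in the claim, and the moduli of the coefficients have sum at most $\eta^{N-j}$. Hence each word has norm at most $C\eta^N$, and $\Vert a^N\Vert\leq C(2\eta)^N$. The spectral radius of $a$ is therefore at most $2\eta$. Since $\eta$ was arbitrary, it is zero.
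\end{proof}

We come to the main result.

\begin{theorem}\label{thm:main}
There exist topologically simple radical Banach algebras. More precisely, the following hold.
\begin{enumerate}
\item Let $(r_N)_{N\geq2}$ be any sequence of strictly positive numbers. Then there exists a separable topologically simple radical Banach algebra $A$ with an isometric involution, such that
\[
\Vert a_1\cdots a_N\Vert\leq r_N\Vert a_1\Vert\cdots\Vert a_N\Vert,
\]
for all $N\geq2$ and $a_1,\ldots,a_N\in A$. It is the completion of a subalgebra of $c_{00}(\Sigma_0)$ in an algebra norm. In particular, there exist topologically simple Banach algebras that are topologically nilpotent.
\item There exists a separable topologically simple radical Banach algebra with an isometric involution and a two-sided approximate identity of norm at most one.
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:banach} and~\ref{prop:dominated} and Theorems~\ref{thm:simple} and~\ref{thm:radical}, $A$ is always separable, topologically simple and radical, and has an isometric involution. It remains to establish the additional properties.

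For (1), we take the discrete case, with
\[
\epsilon_m=\min(1,r_2,r_3,\ldots,r_{2H_m}).
\]
This is allowed, since the numbers $H_m$ do not depend on the $\epsilon_m$. It is enough to show that $\Vert u_1\cdots u_N\Vert\leq r_N$, for $N\geq2$ and $u_1,\ldots,u_N\in U$. Since $U_0=\{0\}$, we may assume that $u_i\in U_{m_i}$ with $m_i\geq1$. Let $m$ be the largest of the $m_i$, so that all $u_i$ are in $T_m$. We apply Lemma~\ref{lem:products}. If $N>2H_m$, then the product is zero. If $N\leq2H_m$, then its norm is at most $\epsilon_m^{N-1}\leq\epsilon_m\leq r_N$. The choice $r_N=1/N!$ gives a topologically nilpotent algebra.

In the discrete case, $P_n$ is a finite disjoint union of copies of $X_n$. Let $T^{\mathrm c}$ be the subalgebra of those kernels that, for some $n$, are continuous on $P_n$ and zero elsewhere. A bounded element of $T_n$ is an $L^1$-limit of continuous functions on $P_n$ with the same bound. By Proposition~\ref{prop:dominated}, $T^{\mathrm c}$ is therefore dense in $A$. For $a\in T^{\mathrm c}$, put $a_k(x)=a(x,\sigma_0^{-k}x)$, where $a$ is extended by zero outside $R$. For each pair $v,w\in W_n$ there is a unique integer $k$ such that $wt=\sigma_0^{-k}(vt)$, for all $t\in X_n$. Hence the $a_k$ are continuous, and only finitely many of them are non-zero. Comparison with \eqref{eq:twisted} shows that $a\mapsto\sum_ka_k\delta^k$ is an injective homomorphism of $T^{\mathrm c}$ into $c_{00}(\Sigma_0)$.

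For (2), we take the continuous case. For $i\geq1$, define a kernel $e_i$ by
\[
e_i(st,s't)=i\qquad(s,s'\in\Omega,\ t\in X_0,\ 1/i<s'-s<2/i),
\]
and let it be zero elsewhere. Then $e_i$ is supported in $R_0$, and $\schur{e_i}\leq1$. It is supported in $P_n$ as soon as $4^n\geq i$. Hence $e_i\in U_0$, and $\Vert e_i\Vert\leq1$.

Let $a\in T_n$. The kernels $e_ia$ and $ae_i$ are in $T_n$, and have Schur norm at most $\schur a$. They are averages of translates of $a$, over distances at most $2/i$, in the $\Omega$-coordinate of the first and the second variable, respectively; here $a$ is extended by zero outside $\Omega$. By \eqref{eq:measure} and the continuity of translation, both tend to $a$ in $L^1(R,\nu)$. By Proposition~\ref{prop:dominated}(1), they tend to $a$ in $A$. Since $T$ is dense and $(e_i)$ is bounded, $(e_i)$ is an approximate identity for $A$.
\end{proof}

The two parts of the theorem cannot be combined. Indeed, if a non-zero Banach algebra has an approximate identity of norm at most one, then $\pi_N=1$ for all $N$.

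\begin{corollary}\label{cor:uncountable}
There are uncountably many pairwise non-isomorphic separable topologically simple radical Banach algebras.
\end{corollary}

\begin{proof}
Let $A_1,A_2,\ldots$ be topologically simple Banach algebras, so that $\pi_N(A_i)>0$, for all $N$ and $i$. Apply Theorem~\ref{thm:main}(1) with $r_N=\min_{i\leq N}\pi_N(A_i)/N!$. If the resulting algebra $A$ were isomorphic to $A_i$ as a Banach algebra, then there would be a constant $C$ such that $\pi_N(A_i)\leq C^{N+1}\pi_N(A)\leq C^{N+1}\pi_N(A_i)/N!$, for all $N\geq\max(i,2)$. This is impossible.
\end{proof}

The odometer is not special. Let $\Sigma=(X,\sigma)$ be a topological dynamical system, and let $\rho$ be an invariant Borel probability measure on $X$. Denote by $\ell^1(\Sigma,\rho)$ the space of all series $\sum_ka_k\delta^k$ with $a_k\in L^1(X,\rho)$ and $\sum_k\Vert a_k\Vert_1<\infty$. By a \emph{Banach algebra over $(\Sigma,\rho)$} we mean a Banach algebra that is a linear subspace of $\ell^1(\Sigma,\rho)$, and whose product is given by \eqref{eq:twisted}, with absolute convergence almost everywhere. If $\rho$ has full support, then $\ell^1(\Sigma)$ is an example. We will use the following theorem of Dye \cite{dye}.

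\begin{theorem}\label{thm:dye}
For any two ergodic invertible measure preserving transformations of non-atomic standard probability spaces, there is a measure preserving isomorphism between invariant subsets of full measure that maps orbits onto orbits.
\end{theorem}

\begin{theorem}\label{thm:systems}
Let $\Sigma=(X,\sigma)$ be a topological dynamical system with $X$ compact and metrizable, and let $\rho$ be an ergodic invariant Borel probability measure. The following are equivalent:
\begin{enumerate}
\item There exists a topologically simple radical Banach algebra over $(\Sigma,\rho)$;
\item $\rho$ is not concentrated on a periodic orbit.
\end{enumerate}
In particular, \textup{(1)} holds for every ergodic $\rho$ if $X$ is infinite and $\Sigma$ is minimal.
\end{theorem}

\begin{proof}
Assume (2). By ergodicity, $\rho$ is non-atomic and almost every point is aperiodic. Theorem~\ref{thm:dye} provides a measure preserving isomorphism $\psi$ from $(X,\rho)$ to $(X_0,\mu_0)$ that, outside null sets, maps the orbits of $\sigma$ onto the classes of $R$ in the discrete case. For $a\in L^1(R,\nu)$, put $a_k(x)=a(\psi x,\psi\sigma^{-k}x)$. For almost every $x$, the points $\psi\sigma^{-k}x$ run exactly once through the class of $\psi x$. Hence $a\mapsto\sum_ka_k\delta^k$ is an isometry of $L^1(R,\nu)$ into $\ell^1(\Sigma,\rho)$, and it transforms the product of kernels into \eqref{eq:twisted}. The image of $A$ is as required in (1).

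Conversely, suppose that $\rho$ is concentrated on an orbit with $n$ points. Then $\ell^1(\Sigma,\rho)$ is the $\ell^1$-algebra of that orbit. By \cite[Theorem~4.5]{dJST}, it is isomorphic to $M_n(\AC(\mathbb T))$, where $\AC(\mathbb T)$ is the algebra of absolutely convergent Fourier series. Let $B$ be a radical Banach algebra over $(\Sigma,\rho)$. Evaluation at the points of $\mathbb T$ gives a separating family of homomorphisms $B\to M_n(\mathbb C)$. A homomorphism does not increase spectral radii, so each image is an algebra of nilpotent matrices. In such an algebra all products of $n$ elements vanish. Hence $B^n=\{0\}$, and $B$ is not topologically simple.
\end{proof}

Our last result concerns the Lie algebra of $A$, with bracket $[a,b]=ab-ba$. By Engel's theorem, a finite dimensional Lie algebra in which all adjoint operators are nilpotent is itself nilpotent. For Banach Lie algebras and quasinilpotent operators, even the existence of a non-trivial closed ideal fails. The algebraic part of the proof is the standard argument of Herstein \cite[Chapter~1]{herstein}.

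\begin{theorem}\label{thm:lie}
The Banach Lie algebra $A$ is not abelian, its only closed Lie ideals are $\{0\}$ and $A$, and $\ad a$ is quasinilpotent for every $a\in A$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:radical}, $\ad a$ is the difference of two commuting quasinilpotent operators, so it is quasinilpotent.

We start with three observations. First, if $a\neq0$, then the span of $AaA$ is dense. Indeed, the elements $a$ with $AaA=\{0\}$ form a closed ideal, which is proper and hence zero, and the span of $AaA$ is an ideal. It follows that $aAa\neq\{0\}$ as well.

Secondly, the span of the commutators is dense. Write the complement of the diagonal in $Y\times Y$ as a countable disjoint union of Borel rectangles $F_i\times F_i'$. Let $f_i$ and $g_i$ be the indicator functions of the disjoint sets $F_i$ and $F_i'$. By Proposition~\ref{prop:dominated}(2), $a=\sum_if_iag_i$, for all $a\in A$. Since $f_i(bc)g_i=[f_ib,cg_i]$ and $A^2$ is dense, the assertion follows.

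Thirdly, the centre is zero. If $a$ is central, then $b(f_iag_i)c=a(bf_i)(g_ic)=0$, for all $b,c\in A$. Hence $f_iag_i=0$ for all $i$, so that $a=0$.

Now let $L$ be a closed Lie ideal. Suppose first that $L$ is abelian. If $a\in L$ and $\Delta=\ad a$, then $\Delta^2=0$. Applying this to a product gives $\Delta(b)\Delta(c)=0$, for all $b,c\in A$. Replacing $c$ with $cb$ gives $\Delta(b)\,c\,\Delta(b)=0$. Hence $\Delta=0$ by the first observation, and $a=0$ by the third. Thus $L=\{0\}$.

Otherwise, choose $a,a'\in L$ with $[a,a']\neq0$, and let $L'=\{b\in A:[b,A]\subset L\}$. This is a closed Lie ideal containing $L$. It is also a subalgebra, since $[bb',c]=[b,b'c]+[b',cb]$. For $b,c\in A$, we therefore have
\[
[a,a']c=[a,a'c]-a'[a,c]\in L',\qquad b[a,a']c=\bigl[b,[a,a']c\bigr]+[a,a']cb\in L'.
\]
By the first observation, $L'=A$. Hence $L$ contains all commutators, and $L=A$ by the second observation.
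\end{proof}

\end{document}
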